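\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\vps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\begin{document}
\title{On the critical dimension for stable solutions\\ in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We consider stable solutions of $-\Delta u=f(u)$ with Dirichlet boundary conditions on a bounded Lipschitz domain in $\R^n$. On smooth domains, and for non-negative, non-decreasing $f$, these satisfy a universal $L^\infty$ estimate if $n\le 9$. We show that the estimate holds on all Lipschitz domains if and only if $n\le4$. For each $n\ge5$ we construct a Lipschitz domain and a smooth, positive, non-decreasing $f$ with an unbounded stable solution of finite energy.
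\end{abstract}

\noindent Mathematics Subject Classification (2020): 35J61, 35B35, 35B45, 35J25.

\smallskip\noindent\textbf{Keywords}: Stable solution, extremal solution, Lipschitz domain, boundary regularity, critical dimension.

\section{Introduction and main results}\label{sec1}

Let $\Om$ be a bounded domain in $\R^n$, $n\ge2$, and let $f\in C^1(\R)$. By a solution of
\begin{equation}\label{e1}
-\Delta u=f(u),\qquad u\ge0,\qquad u\in H_0^1(\Om),
\end{equation}
we mean a locally bounded weak solution. It then belongs to $C^2(\Om)\cap H^3_{\rm loc}(\Om)$. We write $\|\cdot\|_p$ for the norm of $L^p(\Om)$. The domain is called Lipschitz if, near each boundary point and in suitable orthogonal coordinates, it is the region above the graph of a Lipschitz function.

\begin{definition}
\begin{enumerate}
\item[\textup{(i)}] A solution $u$ is stable if
\begin{equation}\label{e2}
\int_\Om f'(u)\xi^2\le\int_\Om|\nabla\xi|^2,\qquad\forall\xi\in C_c^\infty(\Om).
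\end{equation}
\item[\textup{(ii)}] Let $f$ be positive and non-decreasing, with $f(t)/t\to\infty$ as $t\to\infty$. Let $\lambda^*\in(0,\infty)$ be the supremum of those $\lambda$ for which \eqref{e1}, with $\lambda f$ in place of $f$, has a bounded solution. For $0<\lambda<\lambda^*$ let $u_\lambda$ be the smallest such solution. The extremal solution is $u^*=\lim_{\lambda\uparrow\lambda^*}u_\lambda$.
\end{enumerate}
\end{definition}

If $n\ge10$, then $-2\log|x|$ is an unbounded stable solution on the unit ball, with $f(t)=2(n-2)e^t$. Brezis \cite{B} asked whether some $f$ and some $\Om$ give an unbounded extremal solution in lower dimensions. This question led to the search for $L^\infty$ estimates for stable solutions; see \cite{D} and \cite{C3}. Boundedness was proved by Nedev \cite{N} for $n\le3$ and convex $f$. For $n=4$ and smooth $\Om$ it was proved by Cabr\'e \cite{C1} if $\Om$ is convex, and by Villegas \cite{Vi} if $f$ is convex. Dimensions $5$ and $6$ were reached in \cite{CSS} for convex $f$ under growth conditions on $f'$. Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} then proved that bounded stable solutions satisfy
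\begin{equation}\label{e3}
\|u\|_\infty\le C(\Om)\|u\|_1,
\end{equation}
if $n\le9$, $\Om$ is of class $C^3$, and $f$ is non-negative, non-decreasing and convex. The convexity of $f$ was recently shown by Le \cite{L} to be unnecessary. The question of how much regularity of $\partial\Om$ is required was taken up by Erneta \cite{E1,E2}, who reduced $C^3$ to $C^{1,1}$ for convex $f$. To our knowledge it has remained open whether \eqref{e3} extends to Lipschitz domains.

In this paper we decide that question, in every dimension, for the class of non-negative, non-decreasing nonlinearities. Theorem \ref{the1} gives \eqref{e3} for $n\le4$, together with an estimate in terms of the energy which needs no hypothesis on $f$. Theorem \ref{the2} shows that both estimates fail for every $n\ge5$. So the first dimension with singularities drops from $10$ to $5$.

\begin{theorem}\label{the1}
Let $n\le4$, and let $\Om$ be a bounded Lipschitz domain in $\R^n$. There is a constant $C$, depending on $\Om$ only, with the following properties.
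\begin{enumerate}
\item[\textup{(i)}] If $f\in C^1(\R)$, and if $u$ is a bounded stable solution of \eqref{e1}, then
$$\|u\|_\infty\le C\|\nabla u\|_2.$$
\item[\textup{(ii)}] If in addition $f$ is non-negative and non-decreasing, then $\|u\|_\infty\le C\|u\|_1$.
\item[\textup{(iii)}] If $f\in C^1(\R)$ is positive and non-decreasing, and $f(t)/t\to\infty$, then the extremal solution is bounded.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{the2}
Let $n\ge5$. There exist a Lipschitz function $h$ on the unit ball of $\R^{n-1}$, for which
$$\Om=\{(y,z)\in\R^{n-1}\times\R:\ |y|<1,\ h(y)<z<4\}$$
is a Lipschitz domain, and a positive, non-decreasing $f\in C^\infty(\R)$ with $f(t)/t\to\infty$, such that the following holds.
\begin{enumerate}
\item[\textup{(i)}] There are bounded stable solutions $U_j$ of \eqref{e1} with
$$\sup_j\|\nabla U_j\|_2<\infty,\qquad \lim_{j\to\infty}\|U_j\|_\infty=\infty.$$
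\item[\textup{(ii)}] There is an unbounded stable solution $U\in H_0^1(\Om)$. It is bounded outside every neighbourhood of the boundary point $(0,h(0))$.
\end{enumerate}
\end{theorem}

The Lipschitz constant of $h$ is large, $f$ is not convex, and we do not assert that $U$ is extremal. Thus Theorem \ref{the2} does not decide the cases of convex nonlinearities or of extremal solutions for $5\le n\le9$.

The proof of Theorem \ref{the1} starts from the inequality of Sternberg and Zumbrun \cite{SZ}, and from its combination with a Hardy inequality on level sets, which is due to Cabr\'e \cite{C2} (see also \cite{Ca}). These use $|\nabla u|$ as a test function, which cannot be done up to a Lipschitz boundary. We replace $|\nabla u|$ by a convex function of $\nabla u$ which vanishes on a cone containing the inward normals.

In the proof of Theorem \ref{the2} the graph of $h$ forms a nested sequence of slit vertical tubes. In each tube the solution has a front, below which it is much larger than in the preceding tube. That geometry can stabilise fronts goes back to Matano \cite{M}. However, a tube above a graph cannot narrow in the upward direction, and so its walls cannot stop a front from rising. Instead each front is held in place by the preceding one, which acts through the slit. To show that the preceding front is hardly displaced in return we use a pigeonhole argument in a monotone parameter, in the spirit of Struwe's monotonicity trick \cite{S}.

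Theorems \ref{the1} and \ref{the2} are proved in Sections \ref{sec2} and \ref{sec3} respectively.

\section{Proof of Theorem \ref{the1}}\label{sec2}

We begin with a standard lemma, which is also used in Section \ref{sec3}. A subsolution is a bounded $\underline u\in H_0^1(\Om)$ with $\underline u\ge0$ and $-\Delta\underline u\le f(\underline u)$. A supersolution is a bounded $\overline u\in H^1(\Om)$ with $\overline u\ge0$ and $-\Delta\overline u\ge f(\overline u)$.

\begin{lemma}\label{lem1}
Let $f\in C^1(\R)$ be non-decreasing, and let $\underline u$ be a subsolution which lies below some supersolution. Then there is a solution $u\ge\underline u$ which lies below every supersolution above $\underline u$. If $\underline u$ is not a solution, then $u$ is stable.
\end{lemma}

\begin{proof}
The first assertion follows by monotone iteration from $\underline u$. If $\underline u$ is not a solution, then $u-\underline u$ is non-negative, superharmonic and non-zero. Hence it has a positive lower bound on each compact subset of $\Om$. If \eqref{e2} fails, then $-\Delta-f'(u)$ has a negative first Dirichlet eigenvalue on some smooth, relatively compact subdomain. Let $\varphi\ge0$ be its eigenfunction, extended by $0$. For small $t>0$, $u-t\varphi$ is a supersolution above $\underline u$, which is a contradiction.
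\end{proof}

We call $u$ the minimal solution above $\underline u$. It increases with $f$.

Let $e_0$ be a unit vector, $0<\theta\le\frac14$, and $\chi(s)=(s^2+\theta^2/4)^{1/2}-\theta/2$. Where $\nabla u\neq0$ we put
\begin{equation}\label{e4}
\nu=\frac{\nabla u}{|\nabla u|},\qquad s=(\theta-\nu\cdot e_0)_+,\qquad \psi=|\nabla u|\,\chi(s),
\end{equation}
and elsewhere we put $\psi=0$.

\begin{lemma}\label{lem2}
Let $u\in C^2$ satisfy $-\Delta u=f(u)$ and \eqref{e2} on an open set in $\R^4$. For every Lipschitz function $\eta$ with compact support in that set,
\begin{equation}\label{e5}
\int\frac{\psi^2\eta^2}{|x|^2}\le C(\theta)\int\psi^2|\nabla\eta|^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi=I-\nu\otimes\nu$. On $\{\psi>0\}$ we have $\psi=\Phi(\nabla u)$, where $\Phi$ is smooth and homogeneous of degree one, with Hessian
$$|\nabla u|^{-1}\big(\chi''\,\Pi e_0\otimes \Pi e_0+(\chi+(\theta-s)\chi')\,\Pi\big).$$
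Since $-\Delta\nabla u=f'(u)\nabla u$, we obtain $-\Delta\psi=f'(u)\psi-Q$ on that set, where
$$Q=|\nabla u|\big(\chi''|\nabla s|^2+(\chi+(\theta-s)\chi')|\nabla\nu|^2\big).$$
From $\chi\le s$ we get $\chi-s\chi'\ge-\theta\chi'/2$, so that the last coefficient is at least $\theta\chi'/2$. On $(0,2]$ the functions $\chi,\chi',\chi''$ are comparable to $s^2,s,1$ respectively. Moreover $|\Pi\nabla|\nabla u||\le|\Pi D^2u|=|\nabla u||\nabla\nu|$. It follows that
\begin{equation}\label{e6}
\psi^2|\nabla\nu|^2+|\Pi\nabla\psi|^2\le C(\theta)\,\psi Q .
\end{equation}
Test the equation for $\psi$ with $(\psi-t)_+\eta^2$, use \eqref{e2} with $\xi=(\psi-t)_+\eta$, and let $t\downarrow0$. This gives
\begin{equation}\label{e7}
\int_{\{\psi>0\}}\psi Q\eta^2\le\int\psi^2|\nabla\eta|^2 .
\end{equation}

The vector field $Y=\Pi x/|x|^2$ is orthogonal to $\nu$, and
$$\operatorname{div}Y\ge\frac3{|x|^2}-\frac{2|\Pi x|^2}{|x|^4}-\frac{C|\nabla\nu|}{|x|}\ge\frac1{|x|^2}-\frac{C|\nabla\nu|}{|x|}.$$
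As $\psi^2\Pi$ is a $C^1$ function of $\nabla u$, the field $\psi^2\eta^2Y$ is in $W^{1,1}$, and its divergence has integral $0$. Hence
$$\int\frac{\psi^2\eta^2}{|x|^2}\le C\int_{\{\psi>0\}}\frac{\psi|\eta|}{|x|}\Big(\psi|\nabla\nu||\eta|+|\Pi\nabla\psi||\eta|+\psi|\nabla\eta|\Big).$$
Now \eqref{e5} follows from the Cauchy-Schwarz inequality, \eqref{e6} and \eqref{e7}.
\end{proof}

\noindent{\it Proof of Theorem \textup{\ref{the1}}.} (i) We prove that there are $\gamma,c,C,r_*>0$, depending on $\Om$ only, such that
\begin{equation}\label{e8}
\|u\|_\infty\le Cr^{-n}\int_{\{d\ge cr\}}u+Cr^\gamma\|\nabla u\|_2,\qquad 0<r\le r_*,
\end{equation}
where $d$ is the distance to $\R^n\setminus\Om$. By Poincar\'e's inequality this implies (i). The argument is local. We give it for $n=4$; for $n<4$ it applies to $u$ regarded as a function on $\Om\times\R^{4-n}$, where \eqref{e2} holds by Fubini's theorem.

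By the uniform cone property there are $\theta\in(0,\frac14]$ and $r_*>0$ such that for each $x_0\in\Om$ there is a unit vector $e_0$ with
\begin{equation}\label{e9}
x+te\in\Om\quad\text{if}\quad x\in\Om,\ |x-x_0|<4r_*,\ 0\le t\le r_*,\ |e-e_0|\le2\theta.
\end{equation}
Take $x_0$ as the origin. Let $\zeta$ be a smooth cut-off function, supported in $\{|x|<4r_*\}$ and equal to $1$ on $\{|x|\le2r_*\}$.

For $e$ and $t>0$ as in \eqref{e9}, let $w_t=t^{-1}(u-u(\cdot+te))_+$. This is the comparison of $u$ with its translates which is used in the sliding method \cite{BCN}. Since $0\le w_t\le u/t$, we have $\zeta w_t\in H_0^1(\Om)$. Test the difference of the two equations with $\zeta^2w_t$. As $f$ is Lipschitz on the range of $u$, this shows that $\zeta w_t$ is bounded in $H_0^1(\Om)$ as $t\downarrow0$. Hence $\zeta(\partial_eu)_-\in H_0^1(\Om)$. If $e_1,\dots,e_{16}$ are the vertices of a cube with centre $e_0$ and side $2\theta$, then
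$$\psi\le|\nabla u|s=\max_{|e-e_0|\le\theta}(\partial_eu)_-\le\sum_{i=1}^{16}(\partial_{e_i}u)_- .$$
By Hardy's inequality for Lipschitz domains, $\zeta\psi/d\in L^2(\Om)$. Therefore
$$\lim_{t\downarrow0}t^{-2}\int_{\{d<2t\}}\zeta^2\psi^2=0.$$

Consequently \eqref{e5} holds on $\Om$ for $\eta=\zeta\cdot(|x|^2+a^2)^{-\gamma/2}$, where $a,\gamma>0$. Indeed, we may multiply $\eta$ by $\min\{1,(d/t-1)_+\}$ and let $t\downarrow0$. Choose $\gamma$ with $4C(\theta)\gamma^2\le1$. Then the term containing the gradient of the weight is absorbed by the left-hand side, and letting $a\downarrow0$ gives
\begin{equation}\label{e10}
\int_{\Om\cap\{|x|<2r_*\}}\psi^2|x|^{-2-2\gamma}\le C\|\nabla u\|_2^2 .
\end{equation}

Let $|e-e_0|\le\theta/2$. Where $\partial_eu<0$ we have $s\ge\theta/2$. Hence $(\partial_eu)_-\le C\psi$, and
$$u(0)\le u(re)+C\int_0^r\psi(te)\,dt .$$
Averaging over $e$, we find
$$u(0)\le\fint_{\{|x-re_0|<r\theta/2\}}u+C\int_{\Om\cap\{|x|<2r\}}\psi|x|^{-3}.$$
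By \eqref{e9}, $d\ge r\theta/2$ on the ball in the first term. By \eqref{e10} and the Cauchy-Schwarz inequality, the second term is at most $Cr^\gamma\|\nabla u\|_2$. This proves \eqref{e8}.

\medskip\noindent(ii) By \cite[Theorem 1.12]{Ve} there are smooth domains $\Om_k\uparrow\Om$ with uniformly bounded perimeters, and a smooth vector field $X$ on $\R^n$ whose outward normal component on each $\partial\Om_k$ is at least $1$. Let $v_k\in H_0^1(\Om_k)$ solve $-\Delta v_k=f(u)$. Then $v_k\to u$ in $H_0^1(\Om)$. By Rellich's identity,
$$\Big(\int_{\Om_k}f(u)\Big)^2\le C\int_{\partial\Om_k}|\nabla v_k|^2\le C\|\nabla v_k\|_2^2+C\Big|\int_\Om f(u)X\cdot\nabla v_k\Big|.$$
Let $F(t)=\int_0^tf$, so that $0\le F(u)\le uf(u)$. The last integral converges to $-\int F(u)\operatorname{div}X$, and $\int uf(u)=\|\nabla u\|_2^2$. Hence $\|f(u)\|_1\le C\|\nabla u\|_2$, and
$$\|\nabla u\|_2^2\le\|u\|_\infty\|f(u)\|_1\le C\|u\|_\infty\|\nabla u\|_2.$$
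So for a fixed small $r$ the last term in \eqref{e8} is at most $\frac12\|u\|_\infty$. We obtain
\begin{equation}\label{e11}
\|u\|_\infty\le C\int_{\{d\ge cr\}}u .
\end{equation}

\medskip\noindent(iii) The solutions $u_\lambda$ are stable, by Lemma \ref{lem1} with $\underline u=0$. Let $\varphi_1>0$ be the first Dirichlet eigenfunction of $\Om$, with eigenvalue $\mu_1$. Then $\mu_1\int u_\lambda\varphi_1=\lambda\int f(u_\lambda)\varphi_1$. Since $f(t)/t\to\infty$, the integrals $\int u_\lambda\varphi_1$ remain bounded as $\lambda\uparrow\lambda^*$. The assertion follows from \eqref{e11}.\hfill$\square$

\section{Proof of Theorem \ref{the2}}\label{sec3}

Let $n\ge5$. We write $x=(y,z)$, and denote by $B_r$ the ball $\{|y|<r\}$ in $\R^{n-1}$. Functions in $H_0^1$ are extended by $0$. The following facts are used without further mention.
\begin{itemize}
\item If $0\le v\in H_0^1$ satisfies $-\Delta v\le k$, with $k\ge0$ bounded, then so does its extension. In particular $v(x)$ is at most $r^2\sup k$ plus the mean of $v$ over the ball with centre $x$ and radius $r$.
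\item By Kato's inequality, supersolutions may be pasted by taking minima, and subsolutions by taking maxima, provided the traces are suitably ordered where one of the two functions ends.
\end{itemize}

We first prove two lemmas about a single slit tube. Fix a smooth non-decreasing function $g$ with $g=0$ on $(-\infty,1]$, $g>0$ on $(1,\infty)$, and $g=1$ on $[2,\infty)$. Let $G(t)=\int_0^tg$. Fix $v_*\in C_c^\infty(B_1)$ with $\max v_*>1$, and $\Lambda\ge1$ with
\begin{equation}\label{e12}
\frac12\int|\nabla v_*|^2\le\Lambda\int G(v_*).
\end{equation}
Put $C_0=\Lambda+1$, and let $\one$ be the indicator function of $\{|y|<3/2\}$. Let $v_0$ be the torsion function of $\Om_0=B_1\times(0,4)$, that is $v_0\in H_0^1(\Om_0)$ and $-\Delta v_0=1$. Note that $v_0\le1$. The cross-section of the wall of the tube is the compact set
$$K=\{1\le|y|\le2\}\setminus\{y_1>0,\ y_2^2+\dots+y_{n-1}^2<\delta^2\}.$$
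We refer to the part which has been removed as the slit.

\begin{lemma}\label{lem3}
There are $\delta,\eta_0>0$, $\tau_0\in(0,\frac18]$, $H\ge3$ and $0<\beta\le v_0(0,2)/8$ such that the following holds.
\begin{enumerate}
\item[\textup{(i)}] There is $W_0\in H^1_{\rm loc}(\R^{n-1})$ with $-\Delta W_0=\Lambda\one$ off $K$, with $\frac12\le W_0\le\Lambda+\frac12$, and with $W_0\le\frac58$ for $|y|\ge\frac32$.
\item[\textup{(ii)}] Let $0\le v\le C_0$ and $-\Delta v\le C_0$ in $\R^n$. Suppose that $v$ vanishes on $K\times(z-2,z+2)$, and is superharmonic in $B_{1-\tau_0}\times(z-2,z+2)$. If $v(y,z)>1$ for some $y\in B_{3/2}$, then $v(0,z)\ge4\beta$.
\item[\textup{(iii)}] Let $v\in H^1(\R^n)$ vanish on $K\times(z-H,z+H)$, with $0\le v\le C_0$. If $-\Delta v\le\eta_0$ in $B_{3/2}\times(z-H,z+H)$, then $v(0,z)\le\beta/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (ii), $v$ has mean at least $\frac12$ over a ball about $(y,z)$ whose radius is less than $\frac14$ and depends on $C_0$ only. If $\tau_0$ and $\delta$ are small, the slit and the set $\{1-2\tau_0\le|y|\le1\}$ contribute at most $\frac14$ to this mean. So the integral of $v$ over $B_{1-2\tau_0}\times(z-1,z+1)$ is bounded from below. The weak Harnack inequality gives (ii) for all small $\beta$, uniformly for small $\delta$. We fix $\tau_0$ and $\beta$.

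In (iii), $v$ vanishes on the boundary of $B_{3/2}\times(z-H,z+H)$, except on the two ends and on a strip in the slit. The harmonic measure of these sets at $(0,z)$ tends to $0$ as $H\to\infty$ and $\delta\downarrow0$. The source contributes at most $\eta_0$ to $v(0,z)$. This gives (iii) for large $H$ and small $\eta_0,\delta$.

For (i), let $T$ solve $-\Delta T=\one$ in $\R^{n-1}\setminus K$, with $T=0$ on $K$ and at infinity. Comparison with the Newtonian potential of $B_{3/2}$ gives $0\le T\le1$. If $|y|=\frac32$, then taking the mean over a ball of radius $\delta^{1/2}$ gives $T(y)\le C\delta$. By the maximum principle this holds for $|y|\ge\frac32$. We take $W_0=\frac12+\Lambda T$, with $\delta$ small.
\end{proof}

From now on these constants are fixed. We put $K_\tau=\{y:\dist(y,K)\le\tau\}$. The next lemma shows that, for suitable $\lambda$, the values outside the tube decide whether a large solution survives inside it.

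\begin{lemma}\label{lem4}
Let $0<b_-<b_+\le\frac14$ and $R\ge4$. There are $0<\lambda'<\lambda''\le\Lambda$, $\tau\in(0,\tau_0]$, $\ell>0$, and functions $w,W$ on $B_R\times\R$, of class $H^1$ on bounded sets, with the following properties.
\begin{enumerate}
\item[\textup{(i)}] We have $-\Delta w=\lambda'g(w)$ in $(B_R\setminus K_\tau)\times(-\ell,\ell)$, and $w=0$ elsewhere. Furthermore $0\le w\le W_0$, $w\le b_+$ for $|y|=R$, and $w>1$ on a non-empty open set.
\item[\textup{(ii)}] We have $-\Delta W\ge\lambda''g(W)+\tau R^{-2}$ off $K\times(-\infty,\ell]$, and $0\le W\le C_0$. Furthermore
\begin{gather*}
W\ge W_0\ \text{ for } z\le-\ell,\qquad W\ge\tfrac12\ \text{ for }|z|\ge\ell,\qquad W\ge b_-\ \text{ for }|y|=R,\\
W\le\tfrac34\ \text{ if }|y|\ge\tfrac32\text{ or }z\ge\ell.
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
The set $D=B_R\setminus K$ is connected. Let $\omega>0$ be the harmonic function on $D$ with boundary values $1$ on $\partial B_R$ and $0$ on $K$. For $0\le b\le\frac14$ define
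$$\lambda(b)=\inf_{v\in H_0^1(D)\setminus\{0\}}\frac{\frac12\int_D|\nabla v|^2}{\int_D\one\, G(v+b\omega)}.$$
By \eqref{e12}, $\lambda(b)\le\Lambda$. We have $G(v+b\omega)\le(v-\frac34)_+\le\min\{|v|,C|v|^q\}$ for a subcritical exponent $q>2$. So the quotient tends to infinity as the norm of $v$ tends to $0$ or to $\infty$. By compactness the infimum is positive and attained. Since $\omega>0$, and $G$ is strictly increasing where it is positive, $\lambda(b)$ is strictly decreasing. We choose
$$\lambda(b_+)<\lambda'<\lambda''<\lambda(b_-).$$

Let $D_\tau=B_R\setminus K_\tau$, and define $\omega_\tau$ accordingly. Then $\omega_\tau\to\omega$ in $H^1(B_R)$ as $\tau\downarrow0$. Hence there is $\phi\in C_c^\infty(D)$ such that, for small $\tau$, $\phi$ is supported in $D_\tau$ and
\begin{equation}\label{e13}
\int_D\Big(\tfrac12|\nabla\phi|^2-\lambda'\one\, G(\phi+b_+\omega_\tau)\Big)<0.
\end{equation}
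Since $G(v+b_-\omega+\tau)\le G(v+b_-\omega)+4\tau v^2$, we also have for small $\tau$ and some $c>0$,
\begin{equation}\label{e14}
\int_D\Big(\tfrac12|\nabla v|^2-\lambda''\one\, G(v+b_-\omega+\tau)\Big)\ge c\int_D|\nabla v|^2,\qquad\forall v\in H_0^1(D).
\end{equation}
We fix such a $\tau\le\tau_0$. The constants below do not depend on $\ell$.

(i) Let $w$ minimise $I(w)=\int(\frac12|\nabla w|^2-\lambda'\one\, G(w))$ on $D_\tau\times(-\ell,\ell)$, with the boundary values of $\Phi_1=b_+\omega_\tau\min\{1,\ell-|z|\}$. The maximum principle gives $0\le w\le W_0$. So $g(w)=0$ for $|y|\ge\frac32$, and the factor $\one$ may be dropped from the Euler-Lagrange equation. Using $\Phi_1+\phi\min\{1,(\ell-1-|z|)_+\}$ as a competitor, we get from \eqref{e13}
$$I(w)\le\frac12\int|\nabla\Phi_1|^2-c\ell+C.$$
If $w\le1$ everywhere, then $I(w)=\frac12\int|\nabla w|^2\ge\frac12\int|\nabla\Phi_1|^2-C$, because $\omega_\tau$ is harmonic and $\Phi_1-b_+\omega_\tau$ has bounded energy. This is impossible for large $\ell$.

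(ii) Let $V$ minimise $\int(\frac12|\nabla V|^2-\lambda''\one\, G(V+\tau))$ on $D\times(-\ell,\ell)$, with the boundary values of
$$\Phi_2=b_-\omega+(|z|-\ell+1)_+(W_0-b_-\omega).$$
We put $V=\Phi_2$ for $y\in K$. Again $0\le V\le W_0$. Let $v=V-\Phi_2$. The function $\Phi_2-b_-\omega$ is bounded in $H^1$ and in $L^1$. Comparing $V$ with $\Phi_2$, and applying \eqref{e14} on each cross-section, we find $\int|\nabla v|^2\le C$.

By Poincar\'e's inequality there is $z_0$ with $|z_0|\le\ell-3$ and $\int_{\{|z-z_0|<2\}}v^2\le C/\ell$. On this slab $-\Delta v_+\le\Lambda$. So for large $\ell$ we have $v\le\frac18$, and hence $V\le\frac38$, for $|z-z_0|\le1$. Define
$$\widetilde V=\begin{cases}W_0,&z\le-\ell,\\ V,&-\ell<z\le z_0,\\ \min\{V,\frac12\},&z_0<z<\ell,\\ \frac12,&z\ge\ell.\end{cases}$$
The functions $W_0$, $V$ and $\frac12$ are supersolutions for the source $\lambda''\one\, g(\cdot+\tau)$, and $V=W_0\ge\frac12$ for $|z|=\ell$. Hence $\widetilde V$ is a supersolution for this source off $K\times(-\infty,\ell]$. The function $W=\widetilde V+\tau(1-|y|^2/R^2)$ has the required properties.
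\end{proof}

\noindent{\it Proof of Theorem \textup{\ref{the2}}.} The proof is divided into five parts. In part (a) we fix the constants and state an induction hypothesis. In part (b) we construct barriers which leave room for a new tube. In part (c) we insert the tube, and in part (d) we choose the next step of the nonlinearity. In part (e) we pass to the limit.

\medskip
(a) Put $A=4C_0$. By the gradient estimate at a flat boundary there is $C_1\ge C_0$ with the following property. If $0\le v\le C_0$ and $|\Delta v|\le C_0$ in $B_{1/2}\times(p,p+2)$, and if $v=0$ for $z=p$, then
\begin{equation}\label{e15}
v\le C_1(z-p)\qquad\text{in }B_{1/4}\times(p,p+1).
\end{equation}
Put $C_2=2n\,5^{7/2}AC_1$, and choose $R\ge4$ with $\frac43C_2R^{-3/2}\le\beta/4$. We apply Lemma \ref{lem4} with this $R$, and with
$$b_-=2\beta/A,\qquad b_+=3\beta/A.$$
Let $L_0=2\Lambda\sup g'$. Choose $\zeta_0\in(2,4)$ with $8v_0(0,\zeta_0)=v_0(0,2)$, and $\rho\in(0,\frac18]$ with
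$$\tfrac43L_0\rho^2\le1,\qquad\zeta_0+4\rho\le4.$$
Finally $\vps>0$ is taken sufficiently small in terms of all the preceding constants. In parts (a)--(d), $c$ and $C$ denote positive constants which depend on neither $\vps$ nor $j$.

Let $r_j=\vps^j$ and $M_j=A^j$. Let $g_0=1$, and $g_j(t)=M_jr_j^{-2}g(t/M_j)$ for $j\ge1$. We shall construct numbers $\lambda_j\in(0,\Lambda]$, heights $p_j<q_j$, and domains
$$\Om_j=\{|y|<1,\ h_j(y)<z<4\}.$$
Each $h_j$ will have Lipschitz constant at most $L=(2H+2)/(\tau\vps^2)$. We write
$$f_{j,\lambda}=\sum_{i<j}\lambda_ig_i+\lambda g_j,\qquad0<\lambda\le\Lambda.$$
To work \emph{in the units of stage $j$} means to divide lengths by $r_j$ and values of functions by $M_j$. In these units $0\le f_{j,\lambda}\le C_0$ and $0\le f_{j,\lambda}'\le L_0$. For $j\ge1$, $g_j$ becomes $g$, and
\begin{equation}\label{e16}
0\le f_{j,\lambda}-\lambda g\le\Lambda\vps^2\le\min\{\eta_0,\tau R^{-2}\}.
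\end{equation}

The induction hypothesis $(P_j)$ consists of the following statements, in the units of stage $j$.
\begin{enumerate}
\item[1.] We have $h_j=p_j$ on $B_{1-\tau}$, and $q_j-p_j\le(2H+2)/\vps$. The cylinder $B_{1-\tau}\times(p_j,q_j)$ lies in $\Om_j$.
\item[2.] There is $\kappa\ge c\vps$ with $\lambda_j\pm\kappa\in(0,\Lambda]$, and there are solutions $u_j^\pm$ on $\Om_j$ for the nonlinearities $f_{j,\lambda_j\pm\kappa}$, such that $u_j^-\le u_j^+\le C_0$.
\item[3.] There are heights $z^\circ$ and $\zeta$ with $p_j+2\le z^\circ<\zeta\le z^\circ+2H+1$ and $\zeta+4\rho\le q_j$, such that
$$u_j^-(0,z^\circ)\ge4\beta,\qquad u_j^+(0,\zeta)=\beta.$$
\item[4.] The solution $\Theta\in H_0^1(\Om_j)$ of $-\Delta\Theta=g_j(u_j^-)$ satisfies
\begin{equation}\label{e17}
\Theta\ge c\min\{1,z-p_j\}\qquad\text{in }B_{2\rho}\times(p_j,\zeta+3\rho).
\end{equation}
\end{enumerate}
The hypothesis $(P_0)$ holds with $h_0=p_0=0$, $q_0=4$, $z^\circ=2$, $\zeta=\zeta_0$, and
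$$\kappa=2\beta/v_0(0,2),\qquad\lambda_0=3\kappa,\qquad u_0^\pm=(\lambda_0\pm\kappa)v_0,\qquad\Theta=v_0.$$

\medskip
(b) Assume $(P_j)$. In this part and the next we use the units of stage $j$, and write $f_j=f_{j,\lambda_j}$. Put
$$p_{j+1}=z^\circ-(\ell+2)\vps,\qquad q_{j+1}=\zeta+(\ell+2H)\vps.$$
Then $p_{j+1}\ge p_j+1$, $q_{j+1}\le\zeta+\rho$, and $q_{j+1}-p_{j+1}\le2H+2$. Define
\begin{gather*}
m(y,z)=\big(|y|^2+(z-q_{j+1})_+^2+\vps^2\big)^{1/2},\\
N_j=\Om_j\cap\{m<\rho\},\qquad S_j=\{|y|\le3\vps,\ p_j<z\le q_{j+1}\}.
\end{gather*}
Let $\sigma=C_2\vps^{3/2}m^{-7/2}$ on $N_j$, and $\sigma=0$ elsewhere. Let $\Psi\in H_0^1(\Om_j)$ solve $-\Delta\Psi=\sigma$. We need three estimates for $\Psi$.

First, since $n\ge5$,
$$-\Delta m^{-3/2}\ge\tfrac32\big(n-\tfrac92\big)m^{-7/2}\ge\tfrac34m^{-7/2}.$$
Hence $\Psi\le\frac43C_2(\vps/m)^{3/2}$. By the choices of $\rho$ and $R$,
\begin{equation}\label{e18}
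L_0\Psi\le\sigma\ \text{ in }N_j,\qquad\Psi\le\beta/4\ \text{ for }|y|\ge R\vps.
\end{equation}

Next let $(y,z)\in S_j$. The ball with radius $\vps$ and centre $(y,\max\{z,p_j+\vps\})$ lies in $N_j$, and $m\le5\vps$ on it. Comparison with the torsion function of this ball gives
\begin{equation}\label{e19}
\Psi\ge AC_1\min\{1,z-p_j\}\qquad\text{in }S_j.
\end{equation}

Finally, on $\{m\ge\rho/2\}$ both $\Psi$ and $\sigma$ are at most $C\vps^{3/2}$. By the gradient estimate at the flat boundary $\{z=p_j\}$,
$$\Psi\le C\vps^{3/2}\min\{1,z-p_j\}\qquad\text{on }\Om_j\cap\partial N_j.$$
Since $\kappa\ge c\vps$ and $\vps$ is small, \eqref{e17} gives $\Psi\le\kappa\Theta$ there. Outside $N_j$ the function $\Psi$ is harmonic and $\Theta$ is superharmonic. Therefore
\begin{equation}\label{e20}
\Psi\le\kappa\Theta\qquad\text{in }\Om_j\setminus N_j.
\end{equation}

We now put
$$v_j^-=u_j^-+\kappa\Theta-\Psi,\qquad v_j^+=u_j^+-\kappa\Theta+\Psi.$$
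Then $-\Delta v_j^-=f_j(u_j^-)-\sigma$ and $-\Delta v_j^+\ge f_j(u_j^+)+\sigma$. By \eqref{e20},
\begin{equation}\label{e21}
v_j^-\ge u_j^-,\qquad v_j^+\le u_j^+\qquad\text{in }\Om_j\setminus N_j.
\end{equation}
Using \eqref{e21} and the monotonicity of $f_j$ outside $N_j$, and \eqref{e18} and $0\le f_j'\le L_0$ inside $N_j$, we obtain
\begin{equation}\label{e22}
-\Delta v_j^-\le f_j(v_j^-),\qquad-\Delta v_j^+\ge f_j(v_j^+)\qquad\text{in }\Om_j.
\end{equation}
As $-\Delta(u_j^+-u_j^-)\ge2\kappa g_j(u_j^-)$, we have $u_j^+-u_j^-\ge2\kappa\Theta$. Hence
$$v_j^-\le v_j^+,\qquad v_j^-\le u_j^+-\Psi,\qquad v_j^+\ge\Psi.$$
Together with \eqref{e15} and \eqref{e19} this yields
\begin{equation}\label{e23}
v_j^-\le0\ \text{ in }S_j,\qquad v_j^+\ge AC_0\ \text{ in }S_j\cap\{z\ge p_{j+1}\}.
\end{equation}

\medskip
(c) Put $h_{j+1}=h_j$ for $|y|\ge3\vps$. For $|y|<3\vps$ put
$$h_{j+1}(y)=\max\big\{p_j,\ p_{j+1}-L\dist(y,B_{2\vps}),\ q_{j+1}-L\dist(y,\vps K)\big\}.$$
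This describes a slit tube standing on a solid pillar. We have $L\tau\vps\ge q_j-p_j$. It follows that $h_{j+1}$ has Lipschitz constant at most $L$, that $\Om_j\setminus\Om_{j+1}\subset S_j$, and that
\begin{equation}\label{e24}
h_{j+1}=q_{j+1}\ \text{on }\vps K,\qquad h_{j+1}\ge p_{j+1}\ \text{on }B_{2\vps},\qquad h_{j+1}\le p_{j+1}\ \text{on }B_{R\vps}\setminus\vps K_\tau.
\end{equation}
In particular statement 1 of $(P_{j+1})$ holds.

For $|y|<R\vps$ define
$$\hat w(y,z)=Aw\Big(\frac y\vps,\frac{z-z^\circ}\vps\Big),\qquad\hat W(y,z)=AW\Big(\frac y\vps,\frac{z-\zeta}\vps\Big).$$
By statement 3 and the interior gradient estimate, we have for $|y|\le R\vps$
\begin{equation}\label{e25}
u_j^-\ge\tfrac72\beta\ \text{ if }|z-z^\circ|\le\ell\vps,\qquad u_j^+\le\tfrac32\beta\ \text{ if }|z-\zeta|\le\ell\vps.
\end{equation}
Since $u_j^-\le u_j^+$, these two ranges of $z$ are disjoint. From \eqref{e18}, \eqref{e25}, Lemma \ref{lem4} and the inequality $C_0+\beta/4<A/2$ we get
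\begin{equation}\label{e26}
\hat w\le(v_j^-)_+\le v_j^+\le\hat W\qquad\text{for }|y|=R\vps.
\end{equation}
On $\Om_{j+1}$ we define
$$\underline u=\max\{(v_j^-)_+,\hat w\},\qquad\overline u=\min\{v_j^+,\hat W\},$$
where $\hat w$ and $\hat W$ are omitted for $|y|\ge R\vps$.

By \eqref{e23}, \eqref{e24} and \eqref{e26}, $\underline u\in H_0^1(\Om_{j+1})$. By \eqref{e22} and Lemma \ref{lem4}(i) it is a subsolution for $f_{j+1,\lambda'}$.

We have $v_j^+<A$ for $|y|\ge R\vps$. So Lemma \ref{lem4}(ii) and \eqref{e24} give
\begin{equation}\label{e27}
0\le\overline u\le AC_0,\qquad\{\overline u>A\}\subset B_{3\vps/2}\times(p_{j+1},q_{j+1}-2H\vps).
\end{equation}
On the latter cylinder $\overline u=\hat W$, by \eqref{e23}. Thus $g_{j+1}(\overline u)=0$ wherever $\overline u$ differs from $\hat W$. By \eqref{e16} for $j+1$, the function $\hat W$ is a supersolution for $f_{j+1,\lambda''}$ in $\Om_{j+1}\cap\{|y|<R\vps\}$. With \eqref{e22} and \eqref{e26} we conclude that $\overline u$ is a supersolution for $f_{j+1,\lambda''}$ in $\Om_{j+1}$.

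It remains to check that $\underline u\le\overline u$. We know that $(v_j^-)_+\le v_j^+$, and there are three more comparisons.
\begin{itemize}
\item We have $\hat w\le\hat W$. Indeed $w\le W_0$, and $\hat w$ vanishes for $z\ge\zeta-\ell\vps$.
\item We have $\hat w\le v_j^+$. For $|y|\le3\vps$ this follows from \eqref{e23}. For $3\vps<|y|<R\vps$ it follows from \eqref{e26} and the maximum principle, as $\hat w$ is subharmonic and $v_j^+$ is superharmonic there.
\item We have $v_j^-\le\hat W$. In $S_j$ this follows from \eqref{e23}. In the rest of $\Om_j\cap\{|y|<R\vps\}$ it follows from \eqref{e26} and the maximum principle, as $-\Delta v_j^-\le C_0\le A\tau(R\vps)^{-2}\le-\Delta\hat W$ there.
\end{itemize}

\medskip
(d) We now use the units of stage $j+1$, and write $p=p_{j+1}$, $q=q_{j+1}$. For $\lambda\in[\lambda',\lambda'']$ let $u^\lambda$ be the minimal solution above $\underline u$ for $f_{j+1,\lambda}$ on $\Om_{j+1}$. It increases with $\lambda$, vanishes on $K\times(-\infty,q)$, and satisfies $u^\lambda\le\overline u\le C_0$.

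By Lemma \ref{lem4}(i), $\underline u>1$ near a point $(y,z_1)$ with $|y|<\frac32$ and $p+2<z_1<p+2\ell+2<q-2H$. By Lemma \ref{lem3}(ii), $u^\lambda(0,z_1)\ge4\beta$. By \eqref{e27}, \eqref{e16} and Lemma \ref{lem3}(iii), $u^\lambda(0,q-H)\le\beta/2$. So we may define
$$Z(\lambda)=\min\{z>z_1:u^\lambda(0,z)=\beta\}\in(z_1,q-H).$$
This function is non-decreasing, and its values lie in an interval of length at most $(2H+2)/\vps$. Divide $[\lambda',\lambda'']$ into $\lceil(2H+2)/\vps\rceil$ intervals of equal length. Across one of them $Z$ increases by at most $1$. We denote that interval by $[\lambda_{j+1}-\kappa,\lambda_{j+1}+\kappa]$, and put
$$u_{j+1}^\pm=u^{\lambda_{j+1}\pm\kappa},\qquad\zeta^-=Z(\lambda_{j+1}-\kappa),\qquad\zeta=Z(\lambda_{j+1}+\kappa).$$
Then $\kappa\ge c\vps$, so that statement 2 holds, and $\zeta^-\le\zeta\le\zeta^-+1$. We also have
\begin{equation}\label{e28}
u_{j+1}^-(0,z)\ge\beta,\qquad z_1\le z\le\zeta^-.
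\end{equation}

If $\zeta^--2H\le z_1$, then statement 3 holds with $z^\circ=z_1$. Otherwise we apply Lemma \ref{lem3}(iii) at the height $\zeta^--H$. By \eqref{e28} and \eqref{e16} it shows that $u_{j+1}^->1$ at some point $(y,z^\circ)$ of $B_{3/2}\times(\zeta^--2H,\zeta^-)$. Then statement 3 follows from Lemma \ref{lem3}(ii).

Let $\Theta$ be as in statement 4 of $(P_{j+1})$. By \eqref{e16} the function $u_{j+1}^--(\lambda_{j+1}-\kappa)\Theta$ is non-negative, and satisfies the hypotheses of Lemma \ref{lem3}(iii) at every height $z\le q-H$. By \eqref{e28},
$$\Theta(0,z)\ge\beta/(2\Lambda),\qquad z_1\le z\le\zeta^-.$$
Since $0\le\Theta\le C_0/\lambda'$ and $0\le-\Delta\Theta\le1$, the gradient estimate gives $\Theta\ge\beta/(4\Lambda)$ within a distance $c$ of this segment. Recall that $z_1-p\le2\ell+2$ and $\zeta\le\zeta^-+1$. The weak Harnack inequality, and Hopf's lemma at $\{z=p\}$, now give \eqref{e17}.

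The constants $c$ obtained in this part do not depend on those in $(P_j)$. So one choice of $\vps$ serves for all $j$, and the induction is complete.

\medskip
(e) We return to the original units. The functions $h_j$ increase to a function $h$ with Lipschitz constant at most $L$. We have $h=0$ for $|y|\ge3\vps$, and $h\le q_1<4$. Hence $\Om=\{|y|<1,\ h(y)<z<4\}$ is a Lipschitz domain. Let
$$f=\sum_{j\ge0}\lambda_jg_j.$$
The sum is locally finite, so $f$ is smooth, positive and non-decreasing. For $j\ge1$ and $2M_j\le t\le2M_{j+1}$ we have $f(t)/t\ge\lambda'/(2Ar_j^2)$. Thus $f(t)/t\to\infty$.

The cylinders $E_j=B_{2r_j}\times(p_j,q_j)$ decrease, and their closures shrink to the point $(0,h(0))$. We have $N_j\subset E_j$ and $|E_j|\le C\vps^{-1}r_j^n$. Moreover $\Om_j\setminus\Om\subset S_j$.

By \eqref{e22} and \eqref{e23}, $(v_j^-)_+$ is a subsolution for $f$ on $\Om$. It is not a solution, since $f>0$ and it vanishes on a non-empty open subset of $\Om$. It lies below $u_j^+$. The latter is a supersolution for $f$ on $\Om$, because $u_j^+<M_{j+1}$. By Lemma \ref{lem1} there is a stable solution $U_j$ on $\Om$ with
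$$(v_j^-)_+\le U_j\le u_j^+ .$$
By construction $v_k^-\le u_{k+1}^-\le u_{k+1}^+\le v_k^+$ in $\Om_{k+1}$ for every $k$. Combining this with \eqref{e21}, we find for $i\le j$
\begin{equation}\label{e29}
U_j\le u_i^+\ \text{ in }\Om\setminus E_i,\qquad U_j\ge v_i^-\ \text{ in }\Om\setminus E_{i+1}.
\end{equation}

By \eqref{e18} and \eqref{e25} there is a point $x_i\in\Om$, with $|y|=Rr_{i+1}$, at which $v_i^-\ge3\beta M_i$. It lies outside $E_{i+1}$, and so
\begin{equation}\label{e30}
U_j(x_i)\ge3\beta A^i,\qquad i\le j.
\end{equation}
By \eqref{e27} and \eqref{e29}, $\{U_j>M_i\}\subset E_i$ for $1\le i\le j$. For $i>j$ this set is empty. Since $f\le C_0M_ir_i^{-2}$ on $[0,M_{i+1}]$, we obtain
$$\|\nabla U_j\|_2^2=\int_\Om U_jf(U_j)\le C_0\sum_{i\ge0}M_{i+1}M_ir_i^{-2}|E_i|\le\frac C\vps\sum_{i\ge0}\big(A^2\vps^{n-2}\big)^i .$$
The series converges, as $\vps$ is small. Together with \eqref{e30} this proves (i).

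By \eqref{e29} the $U_j$ are uniformly bounded outside each $E_i$. By interior estimates a subsequence converges in $C^2_{\rm loc}(\Om)$, and weakly in $H_0^1(\Om)$, to a solution $U$. Inequality \eqref{e2} passes to the limit, so that $U$ is stable. It is bounded outside each $E_i$, and $U(x_i)\ge3\beta A^i$ for all $i$ by \eqref{e30}. This proves (ii).\hfill$\square$

\end{document}
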